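\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}\newcommand{\PP}{\mathbb P}\newcommand{\HH}{\mathbb H}
\newcommand{\bA}{\mathbb A}\newcommand{\cO}{\mathcal O}\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}\newcommand{\Xb}{\overline X}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\MW}{MW}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Picard lattices, elliptic fibrations and automorphisms of K3 surfaces in polynomial time}
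\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For K3 surfaces over number fields, varying in any fixed family, we show that the geometric Picard lattice and a complete, irredundant list of genus $1$ fibrations up to automorphism can be computed in deterministic polynomial time, with explicit equations. If the Picard number is not $2$, the same holds for generators of the automorphism group and for deciding isomorphism. The results are unconditional. The geometric core is an effective form of Sterk's cone theorem, with bounds polynomial in the discriminant, which holds for all complex projective K3 surfaces of Picard number other than $2$ and fails in Picard number $2$.
\end{abstract}

\section{Introduction}

Square roots that no change of variables can remove are a recurring obstacle in the evaluation of Feynman integrals. Behind such a root there is often a K3 surface
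\begin{equation}\label{eq:root}
w^2=f(x,y).
\end{equation}
One then wants to know its Picard lattice, its elliptic fibrations, and whether it has already appeared in another process.

Besier, Festi, Harrison and Naskr\k{e}cki \cite{BFHN} addressed these questions for the root arising in Drell--Yan scattering. They determined the Picard lattice and the algebraic Brauer group, told the surface apart from that of Bhabha scattering, and found $104{,}600$ genus $1$ fibrations. The classification of the fibrations up to automorphism was left open. Their computation succeeds because two small primes bound the Picard number sharply and because enough curves of low degree can be seen. In this paper we show that the whole programme, including the classification, can be carried out in polynomial time without such good fortune.

\begin{definition}
A \emph{family of K3 surfaces} is a closed subscheme $\cX\subset\PP^N\times B_0$, smooth over an affine $\QQ$-variety $B_0$ (possibly reducible), whose fibres are K3 surfaces. An \emph{input} is a number field $K=\QQ(\theta)\subset\CC$, given by the minimal polynomial of $\theta$ and an isolating rectangle, together with a point $b\in B_0(K)$. Its \emph{size} $s$ is its length in bits. We write $X$ for the fibre over $b$, $\Xb$ for its base change to $\overline\QQ$, and $H$ for the hyperplane class. The \emph{degree} of a class $v$ is $H\cdot v$.
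\end{definition}

\begin{remark}
The reader may think of all smooth quartics. Polynomial time then means polynomial in the number of digits of the coefficients. The field $K$ is part of the input.
\end{remark}

\noindent Our first result is the following.

\begin{theorem}\label{t:main}
For every family of K3 surfaces there is a deterministic algorithm which, in time polynomial in $s$,
\begin{enumerate}
\item[(i)] computes equations of curves that generate $\Pic\Xb$ together with $H$, the intersection form, the Galois action, and the group $\Br_1X/\Br_0X$;
\item[(ii)] computes exactly one genus $1$ fibration from each $\Aut\Xb$-orbit, as a rational function on $\Xb$, and decides which of them have a section;
\item[(iii)] if $\rho(\Xb)\ne2$, computes formulas for a set of generators of $\Aut\Xb$;
\item[(iv)] if $\rho(\Xb)\ne2$, decides whether $\Xb$ is isomorphic to a second given member of the family, and if so finds an isomorphism.
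\end{enumerate}
\end{theorem}

\noindent Part (i) is proven in Section~\ref{s:ode}, and the other parts in Section~\ref{s:algo}. Singular models are covered as well.

\begin{corollary}\label{c:roots}
Fix $e$. For $f\in K[x,y]$ of degree at most $e$, one can decide in polynomial time whether \eqref{eq:root} is geometrically birational to a K3 surface, and if so perform (i)--(iv) for that surface. In particular, outside Picard number $2$, one can decide in polynomial time whether two such roots define geometrically birational surfaces.
\end{corollary}

Recall that genus $1$ fibrations correspond to primitive nef classes of square $0$ \cite{PSS}. By Sterk's theorem \cite{Sterk} they form finitely many orbits, and the automorphism group is finitely generated. To search for representatives one must know how far to look. Our second result, proven in Section~\ref{s:cone}, provides this.

\begin{theorem}\label{t:cone}
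There is an absolute constant $\kappa$ with the following property. Let $X$ be a complex projective K3 surface with $\rho(X)\neq2$, let $\Delta=|\mathrm{disc}\Pic X|$, and let $H$ be an ample class.
\begin{enumerate}
\item[(a)] Let $v$ be a nef class with $v^2>0$, the class of a genus $1$ fibration, or the class of a $-2$-curve. Then some $\varphi\in\Aut X$ satisfies
\[H\cdot\varphi^*v\le\bigl(\Delta\,H^2\max(1,v^2)\bigr)^\kappa.\]
\item[(b)] The group $\Aut X$ is generated by the $\varphi$ with $H\cdot\varphi^*H\le(\Delta H^2)^\kappa$.
\item[(c)] If two genus $1$ fibrations of degree at most $D$ are in the same orbit, then one is carried to the other by some $\varphi$ with $H\cdot\varphi^*H\le(D\Delta H^2)^\kappa$.
\end{enumerate}
\end{theorem}

\noindent Part (b) is false for $\rho=2$ (cf.\ Remark~\ref{r:two}). We do not know whether Theorem~\ref{t:main}(iv) holds in that case. Our results concern complexity: the algorithm has finitely many constants and formulas built in, which depend on the family, and its exponent is far too large for practical use. We have not run it on the Drell--Yan surface.

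The paper is organised as follows. Section~\ref{s:back} reviews earlier work and the computational tools. In Section~\ref{s:size} we bound $\Delta$ in terms of $s$. In Section~\ref{s:ode} we find curves by solving a differential equation. Section~\ref{s:cone} treats the nef cone, and Section~\ref{s:algo} the fibrations and automorphisms.

\section{Background and motivation}\label{s:back}

\subsection{Earlier work}

The usual way to bound a Picard number is van Luijk's reduction method \cite{vL}. Charles \cite{Charles} turned it into an algorithm whose termination uses the Hodge conjecture for $X\times X$. Poonen, Testa and van Luijk \cite{PTvL} compute N\'eron--Severi groups under the Tate conjecture, which is known for K3 surfaces. Both are searches without a running time bound.

Closest to Theorem~\ref{t:main}(i) is the work of Hassett, Kresch and Tschinkel \cite{HKT}. For K3 surfaces of degree $2$ they combine the Kuga--Satake construction with the estimates of Masser and W\"ustholz, and then look for curves in Hilbert schemes. They prove effectivity, without a complexity bound. Section~\ref{s:size} is a quantitative form of their idea. On the numerical side, Lairez and Sert\"oz \cite{LS} certify a given relation among the periods of a quartic, using a number of digits exponential in the size of the relation.

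Given the lattice, fibrations are classified by the method of Kneser and Nishiyama \cite{Nis}, and automorphism groups are computed, under suitable hypotheses, by Borcherds' method \cite{Shimada}. We know of no previous polynomial bound for any part of Theorem~\ref{t:main} or Theorem~\ref{t:cone}.

Two further ideas are borrowed. Li and Margulis \cite{LM} used a uniform spectral gap to obtain polynomial bounds for equivalences of quadratic forms and for generators of their orthogonal groups. We apply this idea to the congruence subgroup required by the Torelli theorem. The differential equation of Section~\ref{s:ode} goes back to Picard and Manin \cite{Manin}, and the use of truncated power series to find algebraic solutions is in the spirit of \cite{BCCW}.

\subsection{Computing with a fixed number of variables}\label{ss:tools}

A quantity is \emph{polynomially bounded} in $A\ge1$ if it is at most $(2A)^c$. Constants $c$ may change from line to line. They are absolute in Subsection~\ref{ss:norms} and Section~\ref{s:cone}, and depend on the family elsewhere. We use three standard facts.
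\begin{enumerate}
\item[(T1)] Over number fields, linear algebra, factorisation of univariate polynomials and adjunction of a root take polynomial time \cite{Lenstra}.
\item[(T2)] If the number of variables is fixed, determinants of polynomial matrices can be expanded in polynomial time, by interpolation. A Boolean combination of polynomial equations with finitely many complex solutions can then also be solved in polynomial time. This follows from \cite{Collins}, on treating $\theta$ as an unknown and separating real and imaginary parts.
\item[(T3)] In characteristic $0$, a homogeneous ideal in $N+1$ variables generated in degrees at most $d$ has regularity at most $(2d)^{2^N}$ \cite{BM}. So, for fixed $N$, Hilbert polynomials and membership in the saturation reduce to linear algebra of polynomial size.
\end{enumerate}

A \emph{curve} is an effective divisor $Z$, given by forms that generate its ideal sheaf $I_Z$ on $X$. By (T3) we can compute intersection numbers in polynomial time, since
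\[Z\cdot Z'=\chi(\cO_Z)+\chi(\cO_{Z'})-\chi(\cO_{Z+Z'}).\]
We can also compute $H^0(X,Z+nH)$. Choose a form $G$ of degree $m$ that vanishes on $Z$ but not on $X$, with $m+n$ so large that forms give all sections of $\cO_X(m+n)$. Write $\operatorname{div}G=Z+R$. The required sections are the forms $F$ of degree $m+n$ vanishing on $R$. This is the linear condition $F\cdot I_Z\subset(G)$ on sheaves.

\section{The size of the Picard lattice}\label{s:size}

\subsection{Norms}\label{ss:norms}

Let $\Lambda$ be the Picard lattice of a complex projective K3 surface, of rank $\rho\le20$ and discriminant $\pm\Delta$. The vectors $x$ in the positive cone of $\Lambda_\RR$ with $x^2=1$ form a hyperbolic space $\HH$, with $\cosh d(x,y)=x\cdot y$. Each $x\in\HH$ defines a Euclidean norm
\[\|v\|_x^2=2(v\cdot x)^2-v^2,\]
for which $\Lambda$ has covolume $\sqrt\Delta$. One has
\begin{equation}\label{eq:norm}
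|v\cdot w|\le\|v\|_x\|w\|_x,\qquad \|v\|_y\le e^{d(x,y)}\|v\|_x,\qquad \|x\|_y^2=\cosh 2d(x,y).
\end{equation}
Let $m(x)$ be the least norm of a non-zero vector of $\Lambda$. For $L\in\Lambda$ in the positive cone put $x_L=L/\sqrt{L^2}$. Squared norms at $x_L$ lie in $(1/L^2)\ZZ$, so $m(x_L)\ge(L^2)^{-1/2}$.

\begin{lemma}\label{l:basis}
Suppose $m(x)\ge\varepsilon$, where $0<\varepsilon\le1$. Then $\Lambda$ has a basis of vectors of norm at most $c\Delta^{1/2}\varepsilon^{1-\rho}$, and at most $(1+2R/\varepsilon)^\rho$ vectors have norm at most $R$.
\end{lemma}
\begin{proof}
Use Minkowski's second theorem and a packing argument, respectively.
\end{proof}

\subsection{A bound for the discriminant}

We need the endomorphism estimate of Masser and W\"ustholz \cite[Theorem and \S6]{MW}. Let $A$ be a principally polarised abelian variety of dimension $g$ over a number field $k$, with Faltings height $h_F(A)$. Then the discriminant of $\End A_{\bar k}$ for the Rosati form $q(u,u')=\tr(u\,u'^\dagger)$ is at most $c\max([k:\QQ],h_F(A))^{c}$, where $c$ depends only on $g$.

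\begin{proposition}\label{p:disc}
In a fixed family, $\Delta=|\mathrm{disc}\Pic\Xb|$ is polynomially bounded in $s$. Moreover, $\Pic\Xb$ is generated by $H$ and by curves of degree polynomially bounded in $s$.
\end{proposition}
\begin{proof}
After stratifying we may assume $B_0$ smooth. Let $P$ be the local system $H^\perp\subset H^2(\cX_b,\ZZ(1))$. The Kuga--Satake construction is algebraic and defined over $\QQ$ \cite{Rizov,MP}. It gives a finite \'etale cover $B\to B_0$, a polarised abelian scheme $\mathcal A\to B$, and an embedding of variations of Hodge structure
\[j\colon P_\QQ\hookrightarrow\End H_1(\mathcal A,\QQ),\qquad q(jv,jv)=-\lambda v^2,\]
with a constant $\lambda>0$. Here $j$ is Clifford multiplication. After a further cover and an isogeny the polarisation is principal. The $q$-orthogonal projection $\mathrm{pr}$ onto $j(P_\QQ)$ is flat and respects Hodge structures. So there is a fixed integer $n\geq1$ such that $n\,j^{-1}\mathrm{pr}$ maps $\End H_1(\mathcal A,\ZZ)$ into $P$.

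Lift $b$ to $B$, over an extension of bounded degree. Theta constants define a morphism from a finite \'etale cover of $B$ to a projective space. The comparison of theta and Faltings heights \cite{Pazuki} therefore gives $h_F(\mathcal A_b)\le c(1+h(b))$, where $h$ is the logarithmic Weil height. Both $h(b)$ and $[K:\QQ]$ are polynomially bounded in $s$, and hence so is the discriminant of the geometric endomorphism ring of $\mathcal A_b$.

On this ring $q$ is integral and positive definite. By Minkowski's theorem it has a basis $u_i$ with $q(u_i,u_i)$ polynomially bounded. The vectors $v_i=n\,j^{-1}\mathrm{pr}(u_i)$ are Hodge classes, and they span $H^\perp\subset\Pic\Xb\otimes\QQ$. Since $u_i-\mathrm{pr}(u_i)$ is also a Hodge class, $\lambda|v_i^2|\le n^2q(u_i,u_i)$. Choosing $\rho-1$ independent $v_i$, we get $\Delta\le H^2\prod|v_i^2|$, which proves the first claim.

By Lemma~\ref{l:basis} there is a basis $e_i$ of polynomially bounded norm at $x_H$. For $k\ge3\|e_i\|_{x_H}$ the class $e_i+kH$ has positive square and positive degree, so it is effective.
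\end{proof}

\section{Computing the Picard lattice via a differential equation}\label{s:ode}

A direct search for curves of degree $D$ involves a number of unknowns that grows with $D$. We replace it with a search for the initial condition of a differential equation, so that the number of unknowns is fixed.

\begin{proposition}\label{p:curves}
Given $b$ and $D$, one can compute in time polynomial in $s+D$ an extension $K'/K$ of degree at most $c$ and curves $Z_1,\dots,Z_k$ over $K'$ with the following property. Every curve of degree at most $D$ on $\Xb$ is linearly equivalent to $Z_i+nH$ for some $i$ and some $n\in\ZZ$.
\end{proposition}

By Noetherian induction it suffices to treat a dense open subset of an integral base. We may also pass to a finite \'etale cover, since $b$ lifts over an extension of bounded degree. We call the resulting smooth affine base $B$, and shrink it when needed. All objects constructed over $B$ are defined over $\QQ$ and independent of the input.

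\subsection{A pencil and its Manin map}

On the generic fibre choose a Lefschetz pencil in $|3H|$. Its members are integral. Otherwise one would be $C_1+C_2$ with $C_1\cdot C_2=1$ and $d:=C_1\cdot H\le3H^2/2$, and the Hodge index theorem would give $3d=C_1^2+1\le 3d/2+1$.

Blow up the base locus and spread out. We obtain $\sigma\colon\widetilde\cX\to\cX$ and a flat map $\pi\colon\widetilde\cX\to B\times\PP^1$ with geometrically integral fibres of arithmetic genus $g$. After a cover of $B$, one exceptional divisor is a section $O$. Let $t$ be the coordinate on $\PP^1$, and let $J$ be the relative Jacobian of the smooth fibres.

The bundle $E=(R^1\pi_*\cO)^\vee$ commutes with base change. We may assume that it has a basis $\omega_1,\dots,\omega_g$ over $B\times\bA^1$. The $\omega_j$ are invariant $1$-forms on the fibres of $J$. Choose a Picard--Fuchs operator
\[\cL=\sum_{i=0}^r a_i\,\partial_t^i,\qquad a_i\in\cO(B)[t],\quad r\ge1,\]
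annihilating the de Rham classes of all the $\omega_j$. We may assume that $a_r$ is monic in $t$ and that $\pi$ is smooth over $S=\{a_r\ne0\}\subset B\times\bA^1$. From now on $J$ is the abelian scheme over $S$.

For $b\in B(\CC)$ and a local holomorphic section $\nu$ of $J_b\to S_b$, put
\[M_j(\nu)=\cL\int_0^{\nu(t)}\omega_j .\]
This is well defined because $\cL$ kills the periods. Let $\MW_b$ be the group of algebraic sections. It consists of the classes in $\Pic\widetilde\cX_b$ of fibre degree $0$, modulo the fibre class, and so is finitely generated.

\begin{lemma}\label{l:poly}
There is an $n_0$ such that, for all $b$ and all $\nu\in\MW_b$, each $M_j(\nu)$ is a polynomial in $t$ of degree at most $n_0$.
\end{lemma}
\begin{proof}
Let $L$ be a line bundle of fibre degree $0$ representing $\nu$, and let $U$ be a small disc around any point of $\PP^1$. The space $\pi^{-1}(U)$ retracts onto an irreducible fibre, so $c_1(L)$ vanishes on it. By the exponential sequence, $L$ is there the exponential of a holomorphic section $v$ of $R^1\pi_*\cO$ over $U$. Then $\langle v,\omega_j\rangle$ is a branch of $\int_0^\nu\omega_j$. It is holomorphic if $\infty\notin U$, so $M_j(\nu)$ is entire. At $\infty$ its pole order is at most that of $\omega_j$, say $k$. Take $n_0=k+\max\deg_ta_i$.
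\end{proof}

\subsection{Sections as integral curves}

Let $T_i\to S$ be the scheme of $i$-jets of sections of $J$ in the direction of $t$. The map $T_r\to T_{r-1}$ is a torsor under the relative tangent bundle of $J$. The next lemma is essentially due to Manin \cite{Manin}.

\begin{lemma}\label{l:jets}
$M_j(\nu)$ is the value on the $r$-jet of $\nu$ of a regular function $\mu_j$ on $T_r$. Translating the jet by a tangent vector $w$ adds $a_r\omega_j(w)$ to $\mu_j$.
\end{lemma}
\begin{proof}
Let $U\subset J$ be an affine open set containing a given point and the origin of its fibre. Lift $\partial_t$ to a vector field $\xi$ on $U$ that kills $\cO(B)$. Extend each relative $1$-form $\alpha$ to a form over $B$ by setting $\alpha(\xi)=0$. If $\alpha$ is closed on the fibres and $\nu_0,\nu$ are local sections in $U$, then Stokes' theorem gives
\[\partial_t\int_{\nu_0}^{\nu}\alpha=\alpha(\nu')-\alpha(\nu_0')+\int_{\nu_0}^{\nu}\mathrm{Lie}_\xi\,\alpha .\]
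The Lie derivative induces the Gauss--Manin connection. As $U$ and $S$ are affine, $\sum a_i\mathrm{Lie}_\xi^i\,\omega_j$ is the relative differential of a regular function on $U$. Iterating the formula with $\nu_0=0$ thus expresses $M_j(\nu)$ as a regular function of the $r$-jet. The top derivative occurs only in $a_r\partial_t^{r-1}\bigl(\omega_j(\nu')\bigr)$. These local expressions glue, because every jet belongs to a local section.
\end{proof}

Let $\mathcal P$ be the affine space of $g$-tuples $p=(p_j)$ of polynomials of degree at most $n_0$, and put $Y=T_{r-1}\times\mathcal P$. By Lemma~\ref{l:jets}, the equations $\mu_j=p_j(t)$ single out one $r$-jet above each point of $Y$. They therefore define an algebraic vector field $\delta$ on $Y$, with $\delta t=1$, along which $b$ and $p$ are constant. Its integral curves are the pairs consisting of the $(r-1)$-jet of a local section $\nu$ and a tuple $p$ with $M(\nu)=p$.

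By Lemma~\ref{l:poly}, the integral curves over $b$ that are rational functions of $t$ correspond bijectively to $\MW_b$. We write $y_\nu$ for the one attached to $\nu$. It is regular on $S_b$.

Cover $Y$ by finitely many affine charts, each closed in an affine space with coordinates $t,y_1,\dots,y_n$. On each of these spaces extend $\delta$ to a polynomial field $\partial_t+\sum f_i\partial_{y_i}$.

Let $\hgt$ be the Weil height of points over $\overline{\CC(t)}$, normalised so that the height of a $\CC(t)$-point is its degree as a map on $\PP^1$. For a fixed morphism $\psi$ between locally closed subvarieties of projective spaces,
\begin{equation}\label{eq:ht}
\hgt\psi(Q)\le c\,\hgt Q,
\end{equation}
since $\psi$ is given by forms on each of finitely many open sets. As $b$ has height $0$, the bounds we deduce from this are uniform in $b$.

For a curve $C\subset\Xb$, let $\nu_C\in\MW_b$ be the class of $\sigma^*C-eO$, where $e=3H\cdot C$.

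\begin{lemma}\label{l:degree}
If $C$ has degree at most $D$, then in every chart that it meets, $y_{\nu_C}$ has height polynomially bounded in $D$.
\end{lemma}
\begin{proof}
On the geometric generic fibre, $\sigma^*C$ is a sum of $e\le3D$ points $Q_i$. Each lies on a component of $C$ or on an exceptional curve, so has height at most $D+1$ in the Segre embedding. By \eqref{eq:ht}, the points $[Q_i-O]$ of $J$ have height at most $cD$, and the addition law satisfies $\hgt(Q+Q')\le c\max(\hgt Q,\hgt Q')$. Adding the $e$ points along a binary tree of depth $\lceil\log_2e\rceil$ gives a polynomial bound for $\hgt\nu_C$. Differentiating $r-1$ times and changing charts multiply heights by at most a constant.
\end{proof}

\subsection{Finding the rational integral curves}

\begin{lemma}\label{l:pade}
Fix a chart. Given $t_0\in\ZZ$ and $D$, one can compute in polynomial time equations for the set of $y^0\in\CC^n$ such that the solution of $y'=f(t,y)$, $y(t_0)=y^0$, is rational of height at most $D$.
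\end{lemma}
\begin{proof}
Let $d=\max(2,\deg f_i)$ and $k=(d+1)(D+1)+1$. The Taylor coefficients $(\delta^ly_i)(t_0,y^0)/l!$ with $l<k$ are polynomials in $y^0$, computable in polynomial time. Consider the linear system
\begin{equation}\label{eq:pade}
q\,y_i\equiv q_i \pmod{(t-t_0)^k},\qquad i=1,\dots,n,
\end{equation}
in polynomials $q,q_1,\dots,q_n$ of degree at most $D$. It has a non-zero solution if $y$ is rational of height at most $D$.

Conversely, in a non-zero solution we have $q\ne0$, and $z=(q_i/q)_i$ agrees with $y$ modulo $(t-t_0)^{k-D}$. Then $q^d(z'-f(t,z))$ is a vector of polynomials of degree at most $d(D+1)$, vanishing at $t_0$ to order at least $k-D-1>d(D+1)$. It is therefore zero, and $z=y$ by uniqueness of solutions.

So the condition is that the columns of the matrix of \eqref{eq:pade} are linearly dependent. Read each column as the list of coefficients of a polynomial in a new variable. The columns are dependent if and only if the Wronskian of these polynomials is zero. By (T2) its coefficients can be computed in polynomial time, and they are the required equations.
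\end{proof}

Choose a small integer $t_0$ with $a_r(b,t_0)\ne0$. In each chart apply Lemma~\ref{l:pade} with the bound of Lemma~\ref{l:degree}, and add the equations of the fibre of $Y$ over $(b,t_0)$. The resulting algebraic set injects into the countable group $\MW_b$, so it is finite. We solve for it by (T2), and recover each $y_\nu$ from \eqref{eq:pade}.

The Galois group acts on the geometric Picard group of $\widetilde\cX_b$, a free group of bounded rank, through a finite group. By Minkowski this finite group has bounded order. Hence all the solutions lie in a single extension $K'$ of bounded degree, which we construct by (T1). We now have a list of sections containing $\nu_C$ for every curve $C$ of degree at most $D$.

\subsection{From sections to curves}

\begin{proof}[Proof of Proposition~\ref{p:curves}]
For any point $\zeta$ of the scheme $J$, the class $\zeta+2gO$ is that of a base point free line bundle over the residue field of $\zeta$. It therefore contains a reduced divisor avoiding the exceptional divisors. By Noetherian induction, $J$ is a finite union of locally closed sets, over each of which we can fix a finite \'etale family of such divisors.

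Evaluate the appropriate family at the generic point of a section $\nu$ in our list. We get a reduced divisor $z$ of degree $2g$ on the generic fibre of $\pi$, defined over $K'(t)$. Let $Z_\nu$ be the image in $X$ of its closure. The degree of this reduced curve is the sum of the heights of the points of $z$ in $\PP^N$, that is, the height of the Chow form of $z$. By \eqref{eq:ht} it is at most a polynomially bounded integer $m$.

The forms of degree $m$ over $K'$ that vanish on $z$ are found by linear algebra. They generate the ideal sheaf of $Z_\nu$. Indeed, given $x\in X$, a general projection to $\PP^2$ is \'etale at $x$, is birational on $Z_\nu$, and maps no other point of $Z_\nu$ to the image of $x$. The cone over the image of $Z_\nu$ then cuts out $Z_\nu$ near $x$.

Finally let $\nu=\nu_C$. The closure of $z$ and $\sigma^*C+(2g-e)O$ are equivalent on the generic fibre. As all fibres are integral, they differ by a multiple of the fibre class. Pushing forward to $X$ gives $Z_\nu\equiv C$ modulo $\ZZ H$.
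\end{proof}

\subsection{An application: the Galois action and the Brauer group}

\begin{proof}[Proof of Theorem~\ref{t:main}(i)]
Apply Proposition~\ref{p:curves} with the degree bound of Proposition~\ref{p:disc}. Then $H$ and the $Z_i$ generate $\Pic\Xb$, which is the free group on them modulo the kernel of their intersection matrix. The Galois closure $K''$ of $K'/K$ has bounded degree over $K$. Conjugating the curves and computing intersection numbers gives the action of $\Gal(K''/K)$. The Hochschild--Serre spectral sequence identifies $\Br_1X/\Br_0X$ with $H^1(\Gal(K''/K),\Pic\Xb)$, which is obtained from a Smith normal form.
\end{proof}

\section{Elliptic fibrations and the nef cone}\label{s:cone}

In this section we prove Theorem~\ref{t:cone}. It is trivial for $\rho=1$, so we assume $\rho\ge3$ and use the notation of Subsection~\ref{ss:norms}.

\subsection{Background on the nef cone}

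We recall some standard facts \cite[Chapters 8 and 15]{Huy}. Let $O^+$ be the group of isometries of $\Lambda$ preserving $\HH$, let $W$ be the Weyl group, and let $G\subset O^+$ be the image of $\Aut X$. If $y$ is nef and $w\in W$, then $wy-y$ is a non-negative combination of $-2$-curves.

Put $\widetilde G=W\rtimes G$, and write $\gamma\mapsto\bar\gamma$ for the projection to $G$. Since $\gamma y\in W\bar\gamma y$,
\begin{equation}\label{eq:fold}
x\cdot\bar\gamma y\le x\cdot\gamma y\qquad\text{for all nef }x,y\text{ and all }\gamma\in\widetilde G .
\end{equation}
By the Torelli theorem, $\widetilde G$ contains every element of $O^+$ acting trivially on $\Lambda^\vee/\Lambda$. In particular it contains
\[\Gamma=\{\gamma\in O^+:\gamma\equiv1\bmod 3\Delta\},\]
a torsion-free subgroup of index at most $(3\Delta)^{\rho^2}$. The quotient $M=\Gamma\backslash\HH$ is a hyperbolic manifold of finite volume $|M|$.

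Congruence quotients have a uniform spectral gap: there is an absolute $\lambda>0$ such that
\begin{equation}\label{eq:gap}
\int_M|\nabla u|^2\ge\frac{\lambda}{2|M|}\iint_{M\times M}\bigl(u(x)-u(y)\bigr)^2
\end{equation}
for all compactly supported Lipschitz functions $u$. For $\rho=3$ this is Selberg's theorem combined with the Jacquet--Langlands correspondence \cite{Selberg,JL}. For $\rho\ge4$ it is due to Burger and Sarnak \cite{BS}.

\subsection{The thick part}

Let $\HH^\circ=\{x\in\HH:m(x)\ge1/2\}$. By \eqref{eq:norm}, the vectors of $\Lambda$ of norm less than $1$ at a given point are isotropic and mutually orthogonal, hence proportional. So the horoballs
\[U_f(\varepsilon)=\{x:\|f\|_x<\varepsilon\},\]
for $f$ primitive, isotropic and in the closure of the positive cone, are pairwise disjoint when $\varepsilon=1$. The set $\HH^\circ$ is the complement of the $U_f(1/2)$. It is connected, because horospheres are connected for $\rho\ge3$.

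For $x\in\HH^\circ$ put $x^\flat=x$. For $x\in U_f(1/2)$, let $x^\flat\in\HH^\circ$ be the point where the geodesic from $f$ through $x$ leaves the horoball.

\begin{lemma}\label{l:flat}
We have $d(x,x^\flat)\le\max(0,-\log m(x))$. If $x$ is nef then so is $x^\flat$, and every root orthogonal to $x$ is orthogonal to $x^\flat$.
\end{lemma}
\begin{proof}
Along the geodesic, $\|f\|$ grows as the exponential of arc length, which gives the first claim. Suppose a root $r$ is orthogonal to a point $z$ of the segment from $x$ to $x^\flat$. Then $|r\cdot f|\le\|r\|_z\|f\|_z\le\sqrt2/2$, so $r\cdot f=0$ and $r$ is orthogonal to the whole geodesic. Hence every root has constant sign on the segment.
\end{proof}

\begin{lemma}\label{l:vol}
We have $|M|\le(2\Delta)^c$. For $x\in\HH^\circ$, the image in $M$ of the unit ball around $x$ has volume at least $(2\Delta)^{-c}$.
\end{lemma}
\begin{proof}
For each $x\in\HH^\circ$ choose a basis $(e_i)$ of norms at most $\beta=c\sqrt\Delta$, by Lemma~\ref{l:basis}. Its Gram matrix has entries at most $\beta^2$ in absolute value, so only $(2\Delta)^c$ matrices occur.

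Suppose $x$ and $x'$ give the same matrix. Then there is a point $y\in O^+x'$ at which the $e_i$ also have norm at most $\beta$. By Cramer's rule and Hadamard's inequality, the coordinates of $x$ in the basis $(e_i)$ are at most $\beta^{\rho-1}$ in absolute value. Thus $\|x\|_y\le\rho\beta^\rho$, and $d(x,y)\le c\log2\Delta$ by \eqref{eq:norm}.

It follows that $\Gamma\backslash\HH^\circ$ is covered by $(2\Delta)^c$ balls of radius $c\log2\Delta$, each of volume at most $(2\Delta)^c$. For $\varepsilon\le1$, the image of $U_f(\varepsilon)$ in $M$ has volume proportional to $\varepsilon^{\rho-2}$. So the image of $U_f(1/2)$ is no larger than that of the collar $U_f(1)\setminus U_f(1/2)\subset\HH^\circ$. This bounds $|M|$.

If $d(x,\gamma x)\le2$, then each $\gamma e_i$ has norm at most $8\beta$ at $x$. By Lemma~\ref{l:basis} there are at most $(2\Delta)^c$ such $\gamma$. This bounds the fibres of the map from the unit ball to $M$.
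\end{proof}

\begin{proposition}\label{p:diam}
There is an $R\le c\log2\Delta$ such that for all $x,y\in\HH^\circ$ some $\gamma\in\Gamma$ satisfies $d(x,\gamma y)\le R$.
\end{proposition}
\begin{proof}
Let $A_k\subset M$ be the ball of radius $k$ around the image of $x$. Apply \eqref{eq:gap} to $u=\max(0,1-d(\cdot,A_k))$. As long as $|A_{k+1}|\le|M|/2$, we get
\[|A_{k+1}|-|A_k|\ge\lambda\,|A_k|\,\frac{|M\setminus A_{k+1}|}{|M|}\ge\frac\lambda2|A_k| .\]
By Lemma~\ref{l:vol}, $|A_k|>|M|/2$ for some $k\le c\log2\Delta$. The same holds around $y$, so the two balls meet.
\end{proof}

\subsection{Proof of Theorem~\ref{t:cone}}

Put $x=x_H^\flat$. This point is nef, and $d(x,x_H)\le\frac12\log H^2$.

\medskip\noindent(a) We first find a nef point $y\in\HH^\circ$ with $\|v\|_y\le\max(2,v^2)$, using Lemma~\ref{l:flat}.
\begin{itemize}
\item If $v^2>0$, take $y=x_v^\flat$.
\item If $v$ is a fibration class, the ray from $x_H$ to $v$ consists of nef points and enters $U_v(1/2)$. Take $y=z^\flat$ for a point $z$ of the ray in this horoball. Then $\|v\|_y=1/2$.
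\item If $v$ is a $-2$-curve, then $L=2H+(H\cdot v)v$ is nef, orthogonal to $v$, and of positive square. Take $y=x_L^\flat$. Then $\|v\|_y=\sqrt2$.
\end{itemize}
Choose $\gamma$ as in Proposition~\ref{p:diam}, and write $\bar\gamma=\varphi^*$. By \eqref{eq:fold}, $d(x,\varphi^*y)\le R$. Hence
\[H\cdot\varphi^*v\le\|H\|_x\,\|\varphi^*v\|_x\le H^2\,e^R\max(2,v^2).\]

\medskip\noindent(b) The open balls of radius $R+1$ around the points of $\widetilde Gx$ cover $\HH^\circ$. Let $G_1$ be generated by the $\gamma\in\widetilde G$ with $d(x,\gamma x)\le2R+2$. Balls belonging to different cosets of $G_1$ are disjoint. As $\HH^\circ$ is connected, $G_1=\widetilde G$.

So the images $\bar\gamma$ of these elements generate $G$. By \eqref{eq:fold} they also move $x$ by at most $2R+2$, whence $H\cdot\bar\gamma H\le(H^2)^2e^{2R+2}$. Automorphisms acting trivially on $\Lambda$ satisfy the bound as well.

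\medskip\noindent(c) Let $\varphi^*f'=f$, where $f$ and $f'$ are the two classes. Put $L=\varphi^*H$, so that $1\le L\cdot f\le D$. For $a\in\Lambda$ orthogonal to $f$, the Eichler transvection
\[E_a(v)=v+(v\cdot f)a-(v\cdot a)f-\tfrac12a^2(v\cdot f)f\]
lies in $O^+$, fixes $f$, and acts trivially on $\Lambda^\vee/\Lambda$. Let $V$ be the negative definite space $\langle H,f\rangle^\perp$, and write
\[E_a(L)=\alpha H+\beta f+u,\qquad u\in V.\]
Then $\alpha=(L\cdot f)/(H\cdot f)\in[1/D,D]$ and $u=L_V+(L\cdot f)a_V$, where the subscript denotes projection to $V$.

Take a basis $(e_i)$ as in Lemma~\ref{l:basis} at $x_H$. The vectors $(e_i\cdot f)H-(H\cdot f)e_i$ are orthogonal to $f$. Their projections span $V$ and have length at most $D\|e_i\|_{x_H}$. So we can choose $a$ such that $|u^2|$ is polynomially bounded in $D\Delta H^2$. The equation $H^2=\alpha^2H^2+2\alpha\beta\,H\cdot f+u^2$ then bounds $\beta\,H\cdot f$, and hence $H\cdot E_a(L)$.

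Write $\bar E_a=\psi^*$. The classes $f$ and $\psi^*f$ are nef and lie in the same $W$-orbit, so they are equal. Thus $\varphi\circ\psi$ pulls $f'$ back to $f$, and $H\cdot\psi^*L\le H\cdot E_a(L)$ by \eqref{eq:fold}. \qed

\begin{remark}\label{r:two}
Let $\rho=2$. If $\Lambda$ is isotropic, its two primitive isotropic classes $f_1,f_2$ of positive degree are the roots of a binary form. By Lemma~\ref{l:basis} they have polynomially bounded degree. An automorphism fixes or swaps them, and in the second case $H\cdot\varphi^*H\le(H\cdot f_1)^2+(H\cdot f_2)^2$. So (a) for fibrations, and (c), remain true.

Part (b) does not. Let $\Lambda$ be the ring of integers of a real quadratic field $F$, with $v^2=4N_{F/\QQ}(v)$. It is the Picard lattice of a K3 surface \cite[Chapter 14]{Huy}. There are no roots or isotropic vectors, so $\Aut X$ is infinite, and $H=1$ is ample. An automorphism that moves $H$ sends it to a totally positive unit, so $H\cdot\varphi^*H$ exceeds the fundamental unit $\varepsilon$. By Yamamoto \cite{Yam}, $\log\varepsilon\ge c(\log\Delta)^3$ with some $c>0$ for infinitely many $F$.
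\end{remark}

\section{Computation of the fibrations and automorphisms}\label{s:algo}

We return to a fixed family. By Theorem~\ref{t:main}(i) the lattice $\Pic\Xb$ is known, and by Proposition~\ref{p:disc} its discriminant is polynomially bounded in $s$. Classes of square at least $-2$ and degree between $0$ and $D$ have norm at most $D+2$ at $x_H$. As the rank is bounded, we can list them in time polynomial in $s+D$.

A class $v$ with $v^2\ge0$ and positive degree is effective. It is nef if and only if $v\cdot r\ge0$ for all roots $r$ with $0<H\cdot r\le H\cdot v$, which we can test. Proposition~\ref{p:curves} writes $v$ as $Z+nH$, and Subsection~\ref{ss:tools} then gives $H^0(\Xb,v)$.

\begin{lemma}\label{l:iso}
Given members $X,X'$ of the family and an integer $D$, one can list in time polynomial in $s+D$ all isomorphisms $\varphi\colon\Xb\to\Xb'$ with $H\cdot\varphi^*H'\le D$, together with their action on Picard lattices.
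\end{lemma}
\begin{proof}
List the nef classes $L$ of degree at most $D$ with $L^2=H'^2$. For each, compute forms $F_1,\dots,F_k$ vanishing on a residual curve $R$ and giving a basis of $H^0(\Xb,L)$. The number $k=2+L^2/2$ is bounded.

Consider the $(N+1)\times k$ matrices $A$, up to scalars, for which the forms $AF$ define a dominant rational map $\varphi\colon\Xb\dashrightarrow\Xb'$. The conditions are that the equations of $X'$ pull back to zero on $X$, and that some Jacobian minor does not vanish on $X$. They involve a bounded number of unknowns.

Write $L=L_0+L_1$, where $L_0$ and $L_1$ are the moving and fixed parts of the linear system $AF$. Both $L$ and $L_0$ are nef, so
\[(\deg\varphi)\,H'^2\le L_0^2\le L\cdot L_0\le L^2=H'^2 .\]
Hence $\varphi$ is birational, and so is an isomorphism. Then $L_0=\varphi^*H'$ is ample and $L_0\cdot L_1=0$, so $L_1=0$. Conversely, each isomorphism with $\varphi^*H'=L$ comes from exactly one $A$. A polarised K3 surface has finitely many automorphisms, so the system has finitely many solutions, and (T2) finds them.

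Finally, suppose forms $P_i$ of degree $m$ generate the ideal sheaf of a curve $Z'\subset\Xb'$. Then the $P_i(AF)$ generate that of $\varphi^*Z'+mR$. Intersecting with our generators gives the class of $\varphi^*Z'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(ii)--(iv)]
(ii) List the primitive nef isotropic classes of degree at most $D=(\Delta H^2)^\kappa$. By Theorem~\ref{t:cone}(a) and Remark~\ref{r:two}, they meet every orbit. Use Lemma~\ref{l:iso} to list the automorphisms with $H\cdot\varphi^*H\le(D\Delta H^2)^\kappa$. By Theorem~\ref{t:cone}(c) and the same remark, these detect every equivalence between the listed classes. For one class $f$ in each orbit, output the quotient of two independent sections of $f$. The fibration has a section if and only if $f\cdot v=1$ for some $v\in\Pic\Xb$.

(iii) Combine Theorem~\ref{t:cone}(b) with Lemma~\ref{l:iso}.

(iv) Suppose $\chi\colon\Xb\to\Xb'$ is an isomorphism. Applying Theorem~\ref{t:cone}(a) to $v=\chi^*H'$ gives an isomorphism $\varphi$ with $H\cdot\varphi^*H'\le(\Delta H^2H'^2)^\kappa$. So the surfaces are isomorphic if and only if Lemma~\ref{l:iso} finds an isomorphism within this bound.
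\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:roots}]
Let $\eta$ be the generic point of an integral subvariety of the space of polynomials of degree at most $e$. Suppose the surface \eqref{eq:root} over $\eta$ is geometrically birational to a K3 surface. Its minimal model is unique, so is defined over $\eta$, and it spreads out together with the birational map over a dense open set.

Otherwise, no fibre over some dense open set is birational to a K3 surface. Indeed, failure of geometric integrality spreads out, and so does a resolution, whose Kodaira dimension, $p_g$ and $q$ are constant in smooth families.

By Noetherian induction we obtain a fixed finite stratification. The strata of the first kind together form a family of K3 surfaces, to which Theorem~\ref{t:main} applies. Birational K3 surfaces are isomorphic, which gives the last statement.
\end{proof}

\end{document}
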